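\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hH}{\widehat{H}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}

\title{The vector field problem up to cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A cobordism class contains a manifold with $r$ independent vector fields exactly when it lifts to a certain Madsen--Tillmann spectrum. We solve this lifting problem for every class in every dimension, up to an error that is logarithmic in $r$. For unoriented classes the answer is given by Stiefel--Whitney numbers, and for complex classes by Chern numbers. For oriented classes it is given by Stiefel--Whitney numbers, Pontryagin numbers, and the power of $2$ dividing the twisted signatures.
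\end{abstract}

\section{Introduction}
Consider a closed smooth $d$-dimensional manifold. Its span is the largest number of pointwise linearly independent tangent vector fields that it carries. Finding the span is a classical problem, see \cite{thomas,AD}, and general answers exist only for a few vector fields. Here we let the manifold vary in its cobordism class $\alpha$, and we write $\spn(\alpha)$ for the largest span of a representative.

B\"okstedt and Svane \cite{BS} relate this number to the spectra $MT(m)$ of \cite{GMTW}: a representative with $r$ vector fields corresponds to a lift of $\alpha$ to $\pi_d(MT(d-r))$. For small $r$, the cobordism problem was studied by Stong \cite{stongfib,stongsub}, Koschorke \cite{koschorke}, and B\"okstedt, Dupont, and Svane \cite{BDS}, whose computations go up to $r=6$ for oriented manifolds. The obstruction groups are built from the stable homotopy groups of classifying spaces in all degrees below $r$, so they cannot be computed in general. We show that $\spn(\alpha)$ can nevertheless be read off from characteristic numbers, up to a logarithmic error that does not depend on $d$.

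Let $r_w(\alpha)$ be the largest $r\leq d$ such that all Stiefel--Whitney numbers of $\alpha$ with a factor $w_i$, $i>d-r$, vanish.

\begin{thm}\label{thmO}
Let $\alpha$ be an unoriented cobordism class and let $r=r_w(\alpha)$. Then
\begin{equation*}
r-\lfloor\log_2(r+1)\rfloor\leq\spn(\alpha)\leq r.
\end{equation*}
\end{thm}

For instance, when $d\geq 4$ is a power of $2$, there is a non-bounding $d$-manifold with $d-\log_2d-1$ independent vector fields, see Example~\ref{example}.

Oriented classes have two more obstructions. Let $r_p(\alpha)$ be the largest $r\leq d$ such that all Pontryagin numbers with a factor $p_i$, $2i>d-r$, vanish. If $\alpha=[M]$ has dimension $d=2n$ and $p(TM)=\prod_{i=1}^n(1+z_i^2)$, the twisted signatures are the integers
\begin{equation*}
\sign(M,V)=\Big\langle\ch(V)\prod_{i=1}^nz_i\coth(z_i/2),[M]\Big\rangle.
\end{equation*}
Let $2^{\nu(\alpha)}$ be the largest power of $2$ that divides $\sign(M,V)$ whenever $V$ is a tensor product of exterior powers of $TM\otimes\C$. We put $\nu(\alpha)=\infty$ if $d$ is odd or if these integers all vanish. That vector fields force divisibility of such indices goes back to Mayer \cite{mayer} and Atiyah and Dupont \cite{AD}, see also \cite{gollinger}. Our main theorem says that there is essentially no further obstruction:

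\begin{thm}\label{thmSO}
Let $\alpha$ be an oriented cobordism class and let $r=\min\{r_w(\alpha),r_p(\alpha),2\nu(\alpha)\}$. Then
\begin{equation*}
r-6\log_2(r+1)\leq\spn(\alpha)\leq r+1.
\end{equation*}
\end{thm}

For complex cobordism, Nguyen identified the rational obstruction in terms of Chern numbers \cite{nguyen1} and showed that there is no $p$-primary obstruction when $p$ is odd and $r<p^2-p$ \cite{nguyen2}. The next theorem has no restriction on $r$ or on the prime.

\begin{thm}\label{thmU}
Let $\alpha$ be a complex cobordism class of dimension $2n$ and let $1\leq r\leq n$. Suppose that all Chern numbers of $\alpha$ with a factor $c_i$, $i>n-r$, vanish. Then $\alpha$ contains an almost complex manifold with $r-\lfloor\log_2r\rfloor$ vector fields that are independent over $\C$.
\end{thm}

We do not determine the optimal error terms.

The proofs do not compute the obstruction groups. The idea is that giving up $k$ vector fields kills the undetected obstructions in a range of degrees that is exponential in $k$. This is made precise in Section~\ref{unit}. In the real case, the homotopical input is a form of the splitting theorem of Kashiwabara and Zare \cite{KZ}, which rests on work of Mitchell and Priddy \cite{MP} and Takayasu \cite{takayasu}. We prove a complex analogue at all primes. Theorems~\ref{thmO} and~\ref{thmU} are deduced in Section~\ref{OU}. The complex analogue also reduces Theorem~\ref{thmSO} to a problem in $MU$-homology. That problem is solved modulo torsion in Section~\ref{free} and for torsion classes in Section~\ref{torsion}.

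\section{Vector fields and Thom spectra}\label{spectra}
Let $G$ be one of $O$, $SO$, and $U$. We write $MTG(m)$ for the Thom spectrum of the negative of the universal bundle over $BG(m)$. As in \cite{BS}, it is shifted to have its bottom cell in degree zero. The inclusion of this cell is called the unit. The colimit over $m$ is the cobordism spectrum $MG$, and the Whitney sum gives pairings
\begin{equation}\label{pairing}
MTG(m)\wedge MTG(k)\to MTG(m+k)
\end{equation}
compatible with the product on $MG$. The cofiber $MG/MTG(m)$ is $m$-connected for $G=O,SO$ and $(2m+1)$-connected for $G=U$.

The restriction $H^*(MG)\to H^*(MTG(m))$ is onto, with $\F_2$ coefficients for $G=O,SO$ and with integer coefficients for $G=U$. Under the Thom isomorphism, its kernel is the ideal generated by the tangential classes $w_i$, respectively $c_i$, with $i>m$. Thus the conditions on Stiefel--Whitney and Chern numbers in the introduction say that the Hurewicz image of $\alpha$ lies in the homology of $MTG(d-r)$, respectively $MTU(n-r)$.

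\begin{lem}\label{geom}
Let $r\geq1$. If $G=O,SO$ and $\alpha\in\pi_d(MG)$ lifts to $MTG(d-r)$, then $\spn(\alpha)\geq r$. If $\alpha\in\pi_{2n}(MU)$ lifts to $MTU(n-r)$, then $\alpha$ contains an almost complex manifold with $r$ vector fields that are independent over $\C$.
\end{lem}

\begin{proof}
For $d$ odd, this is contained in \cite{BS}, Corollary 4.8. In dimension two, the hypothesis forces $\alpha=0$, and we take the torus.

Let $d\geq4$ be even. By the Pontryagin--Thom theorem, $\alpha$ contains a manifold $M$ with a stable isomorphism $\phi$ between $TM$ and $F\oplus\R^r$, or $F\oplus\C^r$ in the complex case. Here $F$ is a $G$-bundle of the complementary rank. By forming connected sums, we make $M$ connected. The Euler characteristic is even since $w_d(M)=0$. We make it zero by connected sums with stably framed copies of $T^d$ and $S^2\times S^{d-2}$, which does not change $\alpha$. The only obstruction to destabilizing $\phi$ lies in $H^d(M;\pi_d(O/O(d)))\cong\Z$, where the coefficients are twisted by the orientation. Twice this obstruction is, up to sign, the difference of the two Euler classes, and both of these vanish.
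\end{proof}

\section{Extending the unit over a large skeleton}\label{unit}
We give $H\F_2$ and $MU$ cell structures with a single $0$-cell and no cells of negative dimension, using only even cells for $MU$. Skeleta are denoted by superscripts. This section is devoted to the following:

\begin{thm}\label{key}
\leavevmode
\begin{itemize}
\item[(a)] For $k\geq1$, the unit $S^0\to MTO(k)$ extends over $H\F_2^{(2^{k+1}-2)}$.
\item[(b)] For $k\geq0$, the unit $S^0\to MTU(k)$ extends over $MU^{(2^{k+2}-3)}$.
\end{itemize}
\end{thm}

Part (a) also follows from \cite{KZ}. There the Steinberg idempotent acts on a Thom spectrum over $B(\Z/2)^k$ by way of an action of $GL_k(\F_2)$. Idempotents were lifted to the classifying space of a torus by Mitchell \cite{mitchell}, but there is no evident group action on the Thom spectra that we need. We realize the idempotent by transfer maps instead, and this proves (a) and (b) together. The algebra is modelled on \cite{MP}.

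Let $\K$ be $\R$ or $\C$, let $c=\dim_\R\K$, and let $G$ be $O$ or $U$ accordingly. Fix a prime $p$, with $p=2$ if $\K=\R$, and assume $k\geq1$. Until the end of the proof, spectra are $p$-completed and cohomology has coefficients in $\F_p$. Put $P=\K P^\infty$ and $Y=MTG(1)$.

If $F$ is a sum of line bundles over $P^k$ with non-zero Euler class $e(F)$, we identify the cohomology of the Thom spectrum $(P^k)^{-F}$ with $e(F)^{-1}\F_p[x_1,\dots,x_k]$. In particular,
\begin{equation*}
H^*(Y^{\wedge k})=U\cdot\F_p[x_1,\dots,x_k],\qquad U=(x_1\dotsm x_k)^{-1}.
\end{equation*}
Let $GL_k(\F_p)$ act on rational functions of the row vector $x$ by $(gf)(x)=\det(g)f(xg)$. In the group algebra, let $\epsilon$ be the average of the diagonal matrices, let $s_i$ be the transposition of $x_i$ and $x_{i+1}$, and let $u_i$ be the sum of the $p$ substitutions $x_{i+1}\mapsto x_{i+1}+ax_i$. The idempotent $\epsilon$ commutes with $s_i$ and $u_i$. Define
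\begin{equation*}
e_i=(1-s_i)u_i\epsilon,\qquad 1\leq i<k.
\end{equation*}

\begin{lem}\label{realize}
The operators $\epsilon$ and $e_i$ preserve $H^*(Y^{\wedge k})$, fix $U$, and are induced by self-maps of $Y^{\wedge k}$.
\end{lem}

\begin{proof}
The operators induced by self-maps form an algebra. For $p=2$ we have $\epsilon=1$. For $p$ odd and $0<a<p$, the $a$th power map on the universal line bundle $\lambda$ gives an equivalence $P^{-\lambda}\simeq P^{-\lambda^a}$. Follow it by the map $P^{-\lambda^a}\to P^{-\lambda}$ over the classifying map of $\lambda^a$. Up to a unit, the composite induces $f(x)\mapsto af(ax)$. Hence all diagonal matrices are realized, and so is $\epsilon$. They clearly fix $U$.

For $e_i$ we may assume $k=2$. The projective bundle of the universal bundle $\gamma\to BG(2)$ is $P^2$, with vertical tangent bundle $\lambda_1^*\otimes\lambda_2$. Consider the composite
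\begin{equation*}
(P^2)^{-\lambda_1-\lambda_2}\to BG(2)^{-\gamma}\to(P^2)^{-\lambda_1-\lambda_2-\lambda_1^*\otimes\lambda_2}\to(P^2)^{-\lambda_1-\lambda_1^*\otimes\lambda_2}\to(P^2)^{-\lambda_1-\lambda_2}.
\end{equation*}
The first map covers the projection, and the second is the fiberwise Pontryagin--Thom map. The third is given by the zero section of $\lambda_2$, and the last covers the map classifying $(\lambda_1,\lambda_1^*\otimes\lambda_2)$. Integration along the fiber is $h\mapsto(h(x,y)-h(y,x))/(y-x)$, so the composite induces
\begin{equation*}
(\theta f)(x,y)=f(x,y-x)+f(y,x-y).
\end{equation*}
Note that $\theta U=U$. If $f=\epsilon f$, then $\epsilon$ takes $f(x,y-x)$ to $-\sum_{a\neq0}f(x,y+ax)$. With $(\tau f)(x,y)=f(y,x)$, this gives $e_1=\epsilon(1+\tau-\theta)\epsilon$. This operator is realized and fixes $U$.
\end{proof}

The next relations are known from work of Kuhn \cite{kuhn}. We include the short verification.

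\begin{lem}\label{braid}
We have $e_i^2=e_i$, $e_ie_j=e_je_i$ for $|i-j|>1$, and $e_ie_{i+1}e_i=e_{i+1}e_ie_{i+1}$.
\end{lem}

\begin{proof}
The group algebra acts faithfully on rational functions, so we may compute with these. First let $k=2$ and $f=e_1h$. The function $\phi=u_1\epsilon h$ is fixed by the triangular matrices. Its translates $\phi_l$ are therefore indexed by the $p+1$ lines $l$ of linear forms, and
\begin{equation}\label{symbol}
f=\phi_x-\phi_y.
\end{equation}
Then $u_1f=\phi_x-\sum_l\phi_l$, so $e_1f=f$. The second relation is clear.

For the third, let $k=3$ and $f=e_1f$. Write $[l_1,l_2,l_3]$ for the translate of $f$ by the substitution $(x,y,z)\mapsto(l_1,l_2,l_3)$. It does not change when the $l_i$ are rescaled, and we set it equal to zero if $l_1$ and $l_2$ are proportional. Then
\begin{equation*}
u_1e_2f=\sum_{a,b}[x,y+bx,z+a(y+bx)]-\sum_{v\in\langle x,z\rangle}[x,z,y+v].
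\end{equation*}
Apply $1-s_1$. In the first sum, the terms with $a=0$ give $e_1f=[x,y,z]$. The other terms give the sum over $0\neq v\in\langle x,y\rangle$ of $[x,v,z+v]-[y,v,z+v]$, which is $[x,y,z+v]$ by \eqref{symbol}. Thus
\begin{equation*}
e_1e_2f=(1-s_2+s_1s_2)\sum_{v\in\langle x,y\rangle}[x,y,z+v].
\end{equation*}
It follows that $e_1e_2e_1=\big(\sum_w\operatorname{sgn}(w)w\big)\big(\sum_uu\big)\epsilon$, where $w$ runs over the permutation matrices and $u$ over the upper unitriangular matrices. Inverse transposition followed by reversal of the coordinates fixes this element and interchanges $e_1$ and $e_2$.
\end{proof}

Let $N=\Ima\epsilon\cap\bigcap_i\Ima e_i\subseteq H^*(Y^{\wedge k})$. Write $P^a$ for the reduced powers, meaning $Sq^{ca}$ when $p=2$. A sequence $(a_1,\dots,a_k)$ of non-negative integers is admissible if $a_i\geq pa_{i+1}$ for all $i<k$.

\begin{lem}\label{basis}
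The classes $P^{a_1}\dotsm P^{a_k}U$ with $(a_1,\dots,a_k)$ admissible form a basis of $N$.
\end{lem}

\begin{proof}
These classes lie in $N$ by Lemma~\ref{realize}. Put $x^{[a]}=x^{(p-1)a-1}$. The monomials $x_1^{[a_1]}\dotsm x_k^{[a_k]}$ with $a_i\geq0$ form a basis of $\Ima\epsilon$, and we order them lexicographically.

Let $(a_1,\dots,a_k)$ be admissible and let $0\leq j_i\leq a_i$. Suppose that the last non-zero $j_i$ is $j_s$ with $s\geq2$. Since $P^{j_s}x^{-1}$ is a polynomial, $P^{j_1}\dotsm P^{j_s}x^{-1}$ is zero or has degree at most
\begin{equation*}
p^{s-1}((p-1)a_s-1)<(p-1)a_1-1.
\end{equation*}
Also $P^ax^{-1}=\pm x^{[a]}$. By the Cartan formula and induction on $k$, the leading monomial of $P^{a_1}\dotsm P^{a_k}U$ is therefore $\pm x_1^{[a_1]}\dotsm x_k^{[a_k]}$.

It remains to see that every non-zero homogeneous $f\in N$ has an admissible leading monomial. By fixing the exponents of all but two consecutive variables, we reduce to $k=2$. Let $x^{[a]}y^{[b]}$ be the leading monomial. We may assume $b\geq1$, so $n=(p-1)b-1\geq0$. As $f$ is symmetric, it is a polynomial divisible by $x^ny^n$. In the notation of \eqref{symbol}, each $\phi_l-\phi_{l'}$ with $l\neq l'$ is a translate of $f$, and so it is divisible by $l^n$ and by $l'^n$. Hence
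\begin{equation*}
f=(\phi_x-\phi_l)+(\phi_l-\phi_y)
\end{equation*}
is divisible by $l^n$ for all $p+1$ lines $l$, and the same holds for its translates. The translates span a non-zero quotient of the Steinberg module of $GL_2(\F_p)$, which is irreducible of dimension $p$. So $f/\prod_ll^n$ has degree at least $p-1$. That is,
\begin{equation*}
(p-1)(a+b)-2\geq(p+1)n+p-1=(p^2-1)b-2,
\end{equation*}
which means $a\geq pb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The case $k=0$ of (b) is trivial. For $k\geq1$, let $e$ be the product of $\epsilon$ and the $e_i$ along a reduced word for the longest permutation. By Lemma~\ref{braid}, it is independent of the word, which can be chosen to start with any given letter. Hence $e_ie=e$ for all $i$, and $e$ is a projection onto $N$. By Lemma~\ref{realize}, it is induced by a self-map. The completed telescope of this map is a wedge summand $Z$ of $Y^{\wedge k}$ with $H^*(Z)=N$.

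Let $X$ be $H\F_2$ in the real case and $BP$ in the complex case. Then $H^*(X)$ has the admissible monomials in the $P^a$ as a basis. The composite
\begin{equation*}
Z\to Y^{\wedge k}\to MTG(k)\to MG\to X
\end{equation*}
takes such a monomial to its value on $U$. By Lemma~\ref{basis}, this is surjective, and it is injective in degrees below $c(p^{k+1}-1)$, where the first admissible monomial of length $k+1$ occurs. So every map to $X$ from a finite complex of smaller dimension lifts to $Z$.

This proves (a), since $MTO(k)$ receives the lift through $Y^{\wedge k}$, whose homotopy groups are finite $2$-groups before completion. For (b), we lift $MU^{(q)}\to BP$ with $q=2^{k+2}-3$. This is possible at every prime. Integrally, the degrees on the bottom cell of maps $MU^{(q)}\to MTU(k)$ form an ideal in $\Z$. Both spectra have finite type, so this ideal generates $\Z_p$ for every $p$. Hence it contains $1$.
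\end{proof}

\begin{rem}
Both ranges are best possible. By Lemma~\ref{basis} for $p=2$, there is a relation between the admissible monomials applied to $U$ in the next degree.
\end{rem}

\section{The unoriented and complex cases}\label{OU}
We now turn Theorem~\ref{key} into a lifting criterion.

\begin{prop}\label{lift}
Let $\alpha\in\pi_d(MG)$ and let $o$ be its image in $\pi_d(X)$, where $X=MG/MTG(m)$.
\begin{itemize}
\item[(i)] If $G=O$, $k\geq1$, $d-m\leq2^{k+1}-2$, and $o$ vanishes in $H_d(X;\F_2)$, then $\alpha$ lifts to $MTO(m+k)$.
\item[(ii)] If $G=U$, $d-2m\leq2^{k+2}-2$, and $o$ vanishes in $MU_d(X)$, then $\alpha$ lifts to $MTU(m+k)$.
\item[(iii)] If $G=SO$, $d-m\leq2^{k+2}-3$, and $o$ vanishes in $MU_d(X)$, then $\alpha$ lifts to $MTSO(m+2k)$.
\end{itemize}
\end{prop}

\begin{proof}
In (i), the connectivity of $X$ shows that $\pi_d(X\wedge H\F_2^{(2^{k+1}-2)})\to H_d(X;\F_2)$ is injective. By Theorem~\ref{key}, $o\wedge1$ is zero in $\pi_d(X\wedge MTO(k))$. Hence $\alpha\wedge1\in\pi_d(MO\wedge MTO(k))$ lifts to $MTO(m)\wedge MTO(k)$. Now apply the pairing \eqref{pairing}. The other two cases are the same, with $MU^{(2^{k+2}-3)}\to MTU(k)$ in place of the real map. In (iii) we follow it by $MTU(k)\to MTSO(2k)$.
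\end{proof}

\begin{proof}[Proof of Theorem \ref{thmO}]
The upper bound is clear. For $r\geq1$, put $k=\lfloor\log_2(r+1)\rfloor$. Then $r\leq2^{k+1}-2$, so Proposition~\ref{lift} (i) applies with $m=d-r$. Lemma~\ref{geom} gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmU}]
Let $m=n-r$. The class $o$ vanishes in integral homology, so it is torsion. Since $X$ has only even cells, $MU_*(X)$ is torsion free, and $o$ vanishes there. For $k=\lfloor\log_2r\rfloor$ we have $2r\leq2^{k+2}-2$. Apply Proposition~\ref{lift} (ii) and Lemma~\ref{geom}.
\end{proof}

\begin{ex}\label{example}
Let $d=2^j\geq4$ and let $M$ be the real projective bundle of $\lambda\oplus\R$ over $\C P^{d/2-1}$. The base has trivial Stiefel--Whitney classes, so $w_i(M)=0$ for $i>2$. The relation $w_1(M)^3=w_2(\lambda)w_1(M)$ shows that $w_1^d[M]\neq0$. Thus $M$ does not bound, and by Theorem~\ref{thmO} it is cobordant to a manifold with $d-j-1$ independent vector fields.
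\end{ex}

\section{Oriented classes modulo torsion}\label{free}
We begin with the necessary condition. It is an instance of the integrality theorem in \cite{mayer}.

\begin{lem}\label{necessary}
If a closed oriented manifold $M$ has $2s$ independent vector fields, then $\nu([M])\geq s$.
\end{lem}

\begin{proof}
Let $d=2n$ and $TM=F\oplus\R^{2s}$. The product of $V$, the signature symbol of $F$, and the Bott class of $\R^{2s}$ is an element of the compactly supported $K$-theory of $TM$. By the index formula \cite{AS}, its index is $\pm\langle\ch(V)\prod z_i\coth(z_i/2),[M]\rangle$, where the product is over the $n-s$ formal roots of $F$. The remaining $s$ roots of $TM$ are zero, so this integer is $\pm2^{-s}\sign(M,V)$.
\end{proof}

For the rest of the paper, fix $k\geq1$ and let $E=BP\langle k\rangle$ at the prime $2$. Its coefficient ring $E_*=\Z_{(2)}[v_1,\dots,v_k]$ is a quotient of $MU_*\otimes\Z_{(2)}$. The goal of this section is a converse of Lemma~\ref{necessary} modulo torsion:

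\begin{prop}\label{modtors}
Let $\alpha\in\pi_d(MSO)$ with $d=2n$. Suppose $2s\leq r_p(\alpha)$ and $s\leq\nu(\alpha)$, and put $j=n-s$.
\begin{itemize}
\item[(i)] The Hurewicz image of $\alpha$ in $MU_d(MSO)[\frac12]$ comes from $MTU(j)$.
\item[(ii)] Modulo torsion, the Hurewicz image of $\alpha$ in $E_d(MSO)$ comes from $MTU(j+k)$.
\end{itemize}
\end{prop}

We need some notation. Let $L=MU_*\subseteq B=H_*(MU;\Z)=\Z[\beta_1,\beta_2,\dots]$. The universal formal group law has exponential $x(z)=z+\sum\beta_iz^{i+1}$ and inverse $\bar x=x(-z)$. Put $q=x\bar x$. Since $q=-x^2+\dotsm$, every $b\in x^{-1}L[[x]]$ has a unique expression
\begin{equation}\label{uv}
b=x^{-1}u(q)+v(q).
\end{equation}
A power series invariant under $x\mapsto\bar x$ has leading term of even order, and so by induction it is a series in $q$. This applies to $\sigma=1/x+1/\bar x$. We call $b$ odd if $b(\bar x)=-b(x)$, that is, if $\sigma u+2v=0$. The same remarks hold for any formal group law over a torsion free ring.

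Let $g(q)=\sum_{i\geq0}g_iq^i$ have indeterminate coefficients and consider the odd series
\begin{equation}\label{odd}
b(x)=\sum_{i\geq0}b_ix^{i-1}=\Big(\frac1x-\frac1{\bar x}\Big)g(q).
\end{equation}
Let $S\subseteq L[g]=L[g_0,g_1,\dots]$ be the $L$-subalgebra generated by the $b_i$. A subscript on $S$ or $L[g]$ denotes the polynomial degree in the $g_i$. For the series \eqref{odd} we have $u=2g$ in \eqref{uv}. Hence
\begin{equation}\label{twog}
b_0=2g_0\quad\text{and}\quad 2g_i\in S_1\text{ for all }i.
\end{equation}
For $\alpha=[M]$ as in the proposition, define
\begin{equation*}
\zeta=(2g_0)^{-s}\Big\langle\prod_{i=1}^nz_i\,b(x(z_i)),[M]\Big\rangle.
\end{equation*}

\begin{lem}\label{integral}
$\zeta$ is a homogeneous polynomial of degree $j$ in the $g_i$ with coefficients in $L\cap2^jB$.
\end{lem}

\begin{proof}
The series $1/x(z)-1/x(-z)$ is twice the odd part of $1/x(z)$. Hence $zb(x(z))=\sum c_iz^{2i}$ with $c_i\in2B[g]_1$ and $c_0=2g_0$. Since $2s\leq r_p(\alpha)$, every monomial symmetric function in the $z_i^2$ involving more than $j$ variables vanishes on $[M]$. So $\zeta$ is an integer polynomial of degree $j$ in the $c_i$, and its coefficients lie in $2^jB$.

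Let $y=e^z-1$ and let $\kappa:B\to\Q[t_1,t_2,\dots]$ be the homomorphism taking $x(z)$ to $y+\sum t_iy^{i+1}$. The Hattori--Stong theorem \cite{hattori,stongnotes} says that a homogeneous element of $B\otimes\Q$ lies in $L$ if its image under $\kappa$ has integer coefficients. Now $\kappa$ takes $b$ to an odd series in $y^{-1}\Z[t,g][[y]]$ for the multiplicative formal group law. For this law $\sigma=-1$, so $u=2v$ in \eqref{uv}. Therefore
\begin{equation*}
\kappa(b)=(2/y+1)\,v(y\bar y)=\coth(z/2)\,v(2-e^z-e^{-z})
\end{equation*}
for a power series $v$ over $\Z[t,g]$. A symmetric integer polynomial in the $e^{z_i}+e^{-z_i}$ is the Chern character of an integer polynomial in the exterior powers of $TM\otimes\C$. Thus the coefficients of $\kappa((2g_0)^s\zeta)$ are integer combinations of twisted signatures. They are divisible by $2^s$, so $\zeta\in L[g]$.
\end{proof}

Write $a(x)=1-x/\bar x=\sum a_ix^i$, so that $xb(x)=a(x)g(q)$. As above, $a_i\in2B$ and $a_0=2$. Modulo decomposables in $B$, we have $a_i\equiv2\beta_i$ for $i$ odd. By Milnor's criterion, see \cite{stongnotes}, the elements $a_{2^l-1}$, $l\geq1$, are part of a set of polynomial generators of $L_{(2)}$. Halving these and keeping the others gives polynomial generators of $B_{(2)}$. A comparison of the monomial bases shows that
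\begin{equation}\label{ideal}
L_{(2)}\cap2^jB_{(2)}=(2,a_1,a_3,a_7,\dots)^j.
\end{equation}
We may take $v_l\in E_*$ to be the image of $a_{2^l-1}$ for $0\leq l\leq k$. Let $I=(v_0,\dots,v_k)\subseteq E_*$. From now on, $S$ denotes the $E_*$-subalgebra of $E_*[g]$ generated by the $b_i$.

The next lemma is a form of the Dedekind--Mertens lemma. As in the theorem of Heinzer and Huneke \cite{HH}, the exponent depends only on the number of generators of $I$. This is what keeps the error logarithmic.

\begin{lem}\label{DM}
$I\cdot E_*[g]_{k+1}\subseteq S_1\cdot E_*[g]_k$.
\end{lem}

\begin{proof}
For degree reasons, the images in $E_*$ of the $a_i$ other than $v_0,\dots,v_k$ are decomposable. Hence
\begin{equation*}
a(x)=\sum_{l=0}^kv_l\,x^{2^l-1}h_l(x),
\end{equation*}
where $h_l(x)\equiv1$ modulo the elements of positive degree in $E_*$. Let $C$ be the matrix whose $(i,l)$ entry is the coefficient of $x^i$ in $x^{2^l-1}h_l(x)g(q)$. It has $k+1$ columns, its entries lie in $E_*[g]_1$, and it takes the vector $(v_l)$ to the vector $(b_i)$. By Cramer's rule, $v_l$ times any maximal minor of $C$ lies in $S_1\cdot E_*[g]_k$.

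It is now enough to show that these minors generate $E_*[g]_{k+1}$. By the graded Nakayama lemma, we may work modulo the elements of positive degree in $E_*$. Then the $(i,l)$ entry is $\pm g_{(i-2^l+1)/2}$, read as zero unless the index is a non-negative integer. Given $j_0\leq\dots\leq j_k$, take the rows $i_l=2j_l+2^l-1$. The diagonal term of the minor is $\pm g_{j_0}\dotsm g_{j_k}$. Both $i_l$ and $2^l$ increase strictly with $l$. By the rearrangement inequality, every other non-zero term has the same sum of indices but a larger sum of squared indices. Downward induction on the sum of squares gives all monomials.
\end{proof}

\begin{proof}[Proof of Proposition \ref{modtors}]
The ring $\bigoplus_mMU_*(MTU(m))$ is the polynomial ring over $L$ on the basis dual to $x^{-1},1,x,\dots\in MU^*(MTU(1))$. Thus pairing a class $\Xi\in MU_*(MTU(m))$ with $\prod_{i=1}^mb(x_i)$ amounts to substituting the $b_i$ for these generators. We denote the result by $\Xi(b)$. The same holds after extending scalars to $L[\frac12]$ or $E_*$. Rationally, and after the ordinary Thom isomorphism,
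\begin{equation*}
\Xi(b)=\Big\langle\prod_{i=1}^mz_i\,b(x(z_i)),\Xi\Big\rangle.
\end{equation*}
Suppose $\Xi(b)=b_0^{m-j}\zeta$. Then the stable class $\prod_i\big(z_i\,b(x(z_i))/b_0\big)$ has the same value on $\Xi$ as on $[M]$. Rationally, $zb(x(z))$ is the generic even power series, so the coefficients of this class span all polynomials in the Pontryagin classes. Hence the image of $\Xi$ in the homology of $MSO$ agrees with the Hurewicz image of $\alpha$ modulo torsion.

Over $L[\frac12]$, such a $\Xi$ exists for $m=j$ by \eqref{twog} and Lemma~\ref{integral}. Since $MU_*(MSO)[\frac12]$ is torsion free, this proves (i).

Over $E_*$, we have $\zeta\in I^jE_*[g]_j$ by Lemma~\ref{integral} and \eqref{ideal}. Applying Lemma~\ref{DM} $j$ times, and then \eqref{twog}, we get
\begin{equation*}
b_0^k\zeta\in2^kI^jE_*[g]_{j+k}\subseteq S_j\cdot2^kE_*[g]_k\subseteq S_{j+k}.
\end{equation*}
So $\Xi$ exists for $m=j+k$, which proves (ii).
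\end{proof}

\section{The torsion classes}\label{torsion}
In this section, ordinary homology has coefficients in $\F_2$. We regard $H_*(MTSO(m))$ as a subgroup of $H_*(MSO)$. The remaining ingredient of Theorem~\ref{thmSO} is:

\begin{prop}\label{tors}
Let $m\geq k+2$. A torsion class in $E_*(MSO)$ whose reduction to $H_*(MSO)$ lies in $H_*(MTSO(m))$ comes from $E_*(MTSO(m+2k+1))$.
\end{prop}

This will be reduced to a statement about the Milnor operations $Q_i$. Let
\begin{equation*}
R=\bigoplus_mH_*(MTO(m))=\F_2[b_0,b_1,\dots].
\end{equation*}
The letters are reused: $b_i$ is now dual to $x^{i-1}\in H^*(MTO(1))$. The $m$th summand $R_m$ consists of the polynomials of degree $m$, and stabilization is multiplication by $t=b_0$.

Put $b=\sum b_ix^{i-1}$. A continuous linear operator on $x^{-1}\F_2[[x]]$ defines a derivation of $R$: apply the operator to $b$ and send $b_i$ to the coefficient of $x^{i-1}$. This construction respects squares and commutators. The operation $Q_i$ is the derivation given by $x^{2^{i+1}}d/dx$. Let $D$ be the derivation given by multiplication by $x$. Then
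\begin{equation}\label{comm}
Q_iD+DQ_i=D^{2^{i+1}},
\end{equation}
and $D^2$ commutes with the $Q_i$. All these derivations kill $t$. Since $D$ is dual to multiplication by $w_1$, it is surjective on $R_m$ for $m\geq1$, with kernel $H_*(MTSO(m))$. Write $K=\Ker D$.

\begin{thm}\label{norm}
Let $y\in K_m$ with $m\geq k+2$. If $t^Ny\in Q_0\dotsm Q_kK$ for some $N$, then $t^{2k+1}y\in Q_0\dotsm Q_kK$.
\end{thm}

The difficulty is that $K$ has no simple description. We shall replace it by the polynomial ring $R$, at the price of adding powers of $D$ to the differential.

Let $\cO=\F_2[\ell_0,\dots,\ell_k]$ and consider the \v Cech complex
\begin{equation*}
\check C=\Big(\bigoplus_i\cO[\ell_i^{-1}]\to\bigoplus_{i<j}\cO[(\ell_i\ell_j)^{-1}]\to\dotsm\to\cO[(\ell_0\dotsm\ell_k)^{-1}]\Big).
\end{equation*}
For a differential $\cO$-module $X$, let $\hH(X)$ be the homology of $X\otimes_\cO\check C$. We use an auxiliary grading in which the $\ell_i$ have degree $1$, the ring $R$ has degree $0$, and the terms of $\check C$ are shifted by $0,2,\dots,2k$. All differentials below have degree $2$. Put $Q=\sum_{i=0}^k\ell_i^2Q_i$.

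The first lemma is the familiar description of Tate cohomology as \v Cech cohomology, compare \cite{greenlees}.

\begin{lem}\label{tate}
Let $V$ be a module over the exterior algebra on $Q_0,\dots,Q_k$ and let $y\in V$ be killed by all $Q_i$. Then $y$ is zero in $\hH^0(V\otimes\cO,Q)$ if and only if $y\in Q_0\dotsm Q_kV$.
\end{lem}

\begin{proof}
The complex splits according to the parities of the exponents of the $\ell_i$, and we keep the part where all are even. The homology of the fiber of $\cO\to\check C$ is spanned by the monomials in which all exponents are negative. In the even part, the top degree is $0$, and it contains only $(\ell_0\dotsm\ell_k)^{-2}$. This gives a natural exact sequence
\begin{equation*}
V\Big/\sum_iQ_iV\to\bigcap_i\Ker Q_i\to\hH^0(V\otimes\cO,Q).
\end{equation*}
If $V$ is free of rank one, the complex is acyclic as soon as some $\ell_i$ is inverted, so $\hH=0$. In this case the first map must take $1$ to $Q_0\dotsm Q_k$. By naturality, it is multiplication by $Q_0\dotsm Q_k$ for all $V$.
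\end{proof}

Let $\ell=\sum_{i=0}^k\ell_ix^{2^i}$ and let a prime denote $d/dx$. The operator $b\mapsto\ell(\ell b)'=\ell^2b'+\ell_0\ell b$ has square zero. So it defines a differential
\begin{equation*}
\xi=Q+\ell_0\sum_{i=0}^k\ell_iD^{2^i}
\end{equation*}
on $R\otimes\cO$. It is a derivation and commutes with $D^2$.

The operator vanishes on the series $b=\ell x^{-2}\sum_{i\geq0}g_ix^{2i}$. Substituting this series gives a homomorphism $R\otimes\cO\to\cO[g_0,g_1,\dots]$ that kills the image of $\xi$ and takes $t$ to $\ell_0g_0$. Follow it by the projection onto
\begin{equation*}
T=\cO[g_0,g_1^2,g_2^2,\dots]
\end{equation*}
that discards all other monomials. Give the $g_i$ degree $-1$ and let $t$ act on $T$ as $\ell_0g_0$. The result is an $\cO[t]$-linear chain map
\begin{equation*}
\rho:(R\otimes\cO,\xi)\to(T,0).
\end{equation*}

\begin{lem}\label{cone}
The group $\hH$ of the mapping cone of $\rho$ is killed by $t^k$.
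\end{lem}

\begin{proof}
Filter $\check C$ by the largest index $h$ for which $\ell_h$ is inverted. Up to a shift, the quotients are quasi-isomorphic to
\begin{equation*}
J_h=\cO[\ell_h^{-1}]/(\ell_0^\infty,\dots,\ell_{h-1}^\infty),\qquad0\leq h\leq k.
\end{equation*}
It is enough to show that $\rho\otimes J_h$ is a homology isomorphism for $h=0$, and that for $h\geq1$ it is surjective on homology with kernel killed by $t$.

Let $h\geq1$. Then $J_h$ is the union of modules over the rings $\Lambda=\cO[\ell_h^{-1}]/(\ell_0,\dots,\ell_{h-1})^N$, and the following choice of coordinates is compatible as $N$ varies. Write $\ell=\ell_0x+x^2\sigma$. Here $\sigma$ is a polynomial in $x^2$. Its coefficient of $x^{2e}$, $e=2^{h-1}-1$, is a unit in $\Lambda$, and the lower ones are nilpotent. Weierstrass division gives
\begin{equation*}
\Lambda[[x^2]]=\bigoplus_{i<e}\Lambda x^{2i}\oplus\sigma\Lambda[[x^2]].
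\end{equation*}
Since $\ell x^{-2}=\ell_0x^{-1}+\sigma$, it follows that
\begin{equation*}
x^{-1}\Lambda[[x]]=x^{-1}\Lambda[[x^2]]\oplus\bigoplus_{i<e}\Lambda x^{2i}\oplus\ell x^{-2}\Lambda[[x^2]].
\end{equation*}
Dividing once more in the last summand, we can write $b$ uniquely as
\begin{equation}\label{coords}
b=g_0\ell x^{-2}+\sum_{i\geq0}\big(A_ix^{2i-1}+\tilde A_i\ell\sigma x^{2i}\big)+\sum_{i<e}\big(C_ix^{2i}+\tilde C_i\ell x^{2i}\big).
\end{equation}
The coefficients $g_0,A_i,\tilde A_i,C_i,\tilde C_i$ are new polynomial generators of $R\otimes\Lambda$. We have
\begin{equation*}
\ell(\ell b)'=\sum_{i\geq0}A_i\ell\sigma x^{2i}+\sum_{i<e}\ell_0C_i\ell x^{2i}.
\end{equation*}
Thus $\xi\tilde A_i=A_i$ and $\xi\tilde C_i=\ell_0C_i$, while $\xi$ kills the other generators. Moreover, $t=\ell_0g_0+A_0$.

The complex $\F_2[A,\tilde A]$ with differential $A\,\partial/\partial\tilde A$ is the direct sum of $\F_2[\tilde A^2]$ and a contractible complex. Applying this to every pair of generators, we find
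\begin{equation*}
H(R\otimes J_h,\xi)=J_h[g_0,\tilde A_i^2,\tilde C_i^2]\oplus H',\qquad\ell_0H'=0.
\end{equation*}
The substitution defining $\rho$ kills the $A_i$ and $C_i$ and fixes $g_0$. It takes the $\tilde A_i$ and $\tilde C_i$ to a basis of the linear span of $g_1,g_2,\dots$. So $\rho$ maps the first summand isomorphically onto $T\otimes_\cO J_h$. Since $A_0$ is a boundary, $t$ acts on homology as $\ell_0g_0$, and hence its image lies in the first summand. If a class is in the kernel of $\rho$, then so is $t$ times the class, which must therefore vanish.

For $h=0$, the element $\ell_0$ is invertible. Then \eqref{coords} holds with the first sum omitted and $e=\infty$. The same computation applies, and now $H'=0$.
\end{proof}

\begin{lem}\label{bounded}
\leavevmode
\begin{itemize}
\item[(i)] Let $m\geq k+2$ and $i\geq-2$. A class in $\hH^i(R_m\otimes\cO,\xi)$ that is killed by a power of $t$ is killed by $t^k$.
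\item[(ii)] $D^2$ acts as zero on $\hH(R\otimes\cO,\xi)[t^{-1}]$.
\end{itemize}
\end{lem}

\begin{proof}
The part $T_m$ of $T$ of polynomial degree $m$ in the $g_i$ is a free $\cO$-module on generators of degree $-m$. So $\hH(T_m)$ is the sum of $T_m$ and the top \v Cech cohomology. The latter lies in degrees at most $-m-(k+1)+2k\leq-3$. Hence $t$ is injective on $\hH^i(T_m)$ in the range of (i). A class as in (i) is therefore in the kernel of $\rho$, and Lemma~\ref{cone} applies.

By the same lemma, $\hH(R\otimes\cO,\xi)[t^{-1}]\cong\hH(T)[t^{-1}]$. Since $t$ acts on $T$ as $\ell_0g_0$, the element $\ell_0$ acts invertibly on this group. By \eqref{comm},
\begin{equation*}
\xi D+D\xi=D^2\big(\ell_0^2+\ell_1^2D^2+\dots+\ell_k^2D^{2^{k+1}-2}\big),
\end{equation*}
so the right hand side acts as zero. The second factor is invertible because $D^2$ is locally nilpotent. This proves (ii).
\end{proof}

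\begin{proof}[Proof of Theorem \ref{norm}]
Let $K'=\Ker D^2$. On $K'\otimes\cO$ we have $\xi=Q+\ell_0^2D$, and on $K\otimes\cO$ we have $\xi=Q$. Multiplication by $t$ is injective on $K$, so all $Q_i$ with $i\leq k$ kill $y$. By Lemma~\ref{tate}, the class $[y]\in\hH^0(K'_m\otimes\cO,\xi)$ is killed by a power of $t$. In each positive polynomial degree there is an exact sequence
\begin{equation*}
\hH^{-2}(R\otimes\cO)\xrightarrow{D^2}\hH^{-2}(R\otimes\cO)\xrightarrow{\partial}\hH^0(K'\otimes\cO)\to\hH^0(R\otimes\cO).
\end{equation*}
Lemma~\ref{bounded} (i) shows that $t^k[y]=\partial w$ for some $w$. A power of $t$ takes $w$ into the image of $D^2$. By (ii), $w$ is killed by a power of $t$, and then by (i) it is killed by $t^k$. Thus $t^{2k}[y]=0$.

To return from $K'$ to $K$, define $\psi(z)=tz+b_1Dz$ for $z\in K'$. We have $Db_1=Q_0b_1=t$ and $Q_ib_1=0$ for $i\geq1$. Together with \eqref{comm}, this gives
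\begin{equation*}
D\psi=0,\qquad Q_0\psi=\psi(Q_0+D),\qquad Q_i\psi=\psi Q_i\quad(i\geq1).
\end{equation*}
So $\psi$ is a $t$-linear chain map $(K'\otimes\cO,\xi)\to(K\otimes\cO,Q)$, and $\psi(y)=ty$. Hence $t^{2k+1}y$ is zero in $\hH^0(K\otimes\cO,Q)$, and Lemma~\ref{tate} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tors}]
The cohomology of $BP\langle i\rangle$ is the Steenrod algebra modulo the left ideal generated by $Q_0,\dots,Q_i$, see \cite{wilson}. Composing the Bockstein maps for $v_0,\dots,v_k$ therefore gives a map $\delta$ from $H\F_2$ to a suspension of $E$ whose reduction to $H\F_2$ is $Q_0\dotsm Q_k$.

We claim that the torsion subgroup of $E_*(MSO)$ equals the image of $\delta$ and injects into $H_*(MSO)$. By Wall's theorem \cite{wall}, $MSO_{(2)}$ is a wedge of suspensions of $H\F_2$ and $H\Z_{(2)}$, so we check these two spectra. The group $E_*(H\F_2)$ injects into $H_*(H\F_2)$ with image $\bigcap_{i\leq k}\Ker Q_i$. This is the image of $Q_0\dotsm Q_k$, because $H_*(H\F_2)$ is free over the exterior algebra. Next, $E_*(H\Z_{(2)})=H_*(E;\Z)$ has no elements of order $4$. Indeed, in terms of the conjugate Milnor generators,
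\begin{equation*}
H_*(E)=\F_2[\zeta_1^2,\dots,\zeta_{k+1}^2,\zeta_{k+2},\dots]
\end{equation*}
has Bockstein homology $\F_2[\zeta_1^2,\dots,\zeta_k^2]$, which lies in even degrees. So the torsion in $E_*(H\Z_{(2)})$ injects into $E_*(H\F_2)$, and it is also the image of $E_*(H\F_2)$ under the Bockstein. The claim follows by naturality.

Now let $\omega$ be the given torsion class and $y\in K_m$ its reduction. By the claim, $t^Ny\in Q_0\dotsm Q_kK$ for some $N$. Theorem~\ref{norm} gives $z\in H_*(MTSO(m+2k+1))$ with $Q_0\dotsm Q_kz=t^{2k+1}y$. The image of $\delta z$ in $E_*(MSO)$ is a torsion class with the same reduction as $\omega$, so it equals $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSO}]
Clearly $\spn(\alpha)$ is at most $r_w(\alpha)$ and at most $r_p(\alpha)$. By Lemma~\ref{necessary}, it is at most $2\nu(\alpha)+1$. This is the upper bound.

For the lower bound, we may assume $r>6\log_2(r+1)$. Let $k=\lceil\log_2r\rceil-2$. Then $k\geq1$, $r\leq2^{k+2}$, and $6k+2<6\log_2r$. Put
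\begin{equation*}
m_1=d-r+2k+1,\qquad m_2=m_1+2k+1.
\end{equation*}

The Hurewicz image of $\alpha$ in $E_d(MSO)$ is the sum of a class from $MTSO(m_1)$ and a torsion class $\omega$. For $d$ even, this is Proposition~\ref{modtors} (ii) with $s=\lfloor r/2\rfloor$, since $2(j+k)\leq m_1$. For $d$ odd, $\alpha$ is itself torsion. Since $r\leq r_w(\alpha)$, the mod $2$ Hurewicz image of $\alpha$ lies in $H_d(MTSO(m_1))$, and hence so does the reduction of $\omega$. As $m_1\geq k+2$, Proposition~\ref{tors} shows that $\omega$ comes from $MTSO(m_2)$.

Let $o$ be the image of $\alpha$ in $\pi_d(X)$, where $X=MSO/MTSO(m_2)$. We have shown that $o$ vanishes in $E_d(X)$. The spectrum $X$ is $m_2$-connected with $d-m_2\leq2^{k+2}-6$, and $BP\to E$ is an isomorphism on homotopy groups below degree $2^{k+2}-2$. So $o$ vanishes in $BP_d(X)$, and therefore in $MU_d(X)_{(2)}$. It also vanishes in $MU_d(X)[\frac12]$. For $d$ even, this is Proposition~\ref{modtors} (i), and for $d$ odd, it holds because $2\alpha=0$. Thus $o$ is zero in $MU_d(X)$.

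By Proposition~\ref{lift} (iii), $\alpha$ lifts to $MTSO(m_2+2k)=MTSO(d-r+6k+2)$. Lemma~\ref{geom} now gives
\begin{equation*}
\spn(\alpha)\geq r-6k-2>r-6\log_2(r+1).\qedhere
\end{equation*}
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} M. F. Atiyah and J. L. Dupont, \emph{Vector fields with finite singularities}, Acta Math. 128 (1972), 1--40.
\bibitem{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968), 546--604.
\bibitem{BDS} M. B\"okstedt, J. L. Dupont, and A. M. Svane, \emph{Cobordism obstructions to independent vector fields}, arXiv:1208.3542.
\bibitem{BS} M. B\"okstedt and A. M. Svane, \emph{A geometric interpretation of the homotopy groups of the cobordism category}, arXiv:1208.3370.
\bibitem{GMTW} S. Galatius, I. Madsen, U. Tillmann, and M. Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009), 195--239.
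\bibitem{gollinger} W. Gollinger, \emph{Madsen--Tillmann--Weiss spectra and a signature problem for manifolds}, Dissertation, M\"unster, 2016.
\bibitem{greenlees} J. P. C. Greenlees, \emph{Commutative algebra in group cohomology}, J. Pure Appl. Algebra 98 (1995), 151--162.
\bibitem{hattori} A. Hattori, \emph{Integral characteristic numbers for weakly almost complex manifolds}, Topology 5 (1966), 259--280.
\bibitem{HH} W. Heinzer and C. Huneke, \emph{The Dedekind--Mertens lemma and the contents of polynomials}, Proc. Amer. Math. Soc. 126 (1998), 1305--1309.
\bibitem{KZ} T. Kashiwabara and H. Zare, \emph{Splitting Madsen--Tillmann spectra II. The Steinberg idempotents and Whitehead conjecture}, arXiv:1511.06738.
\bibitem{koschorke} U. Koschorke, \emph{Vector fields and other vector bundle morphisms -- a singularity approach}, Lecture Notes in Math. 847, Springer, 1981.
\bibitem{kuhn} N. J. Kuhn, \emph{The modular Hecke algebra and Steinberg representation of finite Chevalley groups}, J. Algebra 91 (1984), 125--141.
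\bibitem{mayer} K. H. Mayer, \emph{Elliptische Differentialoperatoren und Ganzzahligkeitss\"atze f\"ur charakteristische Zahlen}, Topology 4 (1965), 295--313.
\bibitem{mitchell} S. A. Mitchell, \emph{Splitting $B(\Z/p)^n$ and $BT^n$ via modular representation theory}, Math. Z. 189 (1985), 1--9.
\bibitem{MP} S. A. Mitchell and S. B. Priddy, \emph{Stable splittings derived from the Steinberg module}, Topology 22 (1983), 285--298.
\bibitem{nguyen1} D. Nguyen, \emph{Cobordism obstructions to complex sections}, arXiv:2310.18613.
\bibitem{nguyen2} D. Nguyen, \emph{Cobordism obstructions to complex sections II: torsion obstructions}, arXiv:2406.18520.
\bibitem{stongnotes} R. E. Stong, \emph{Notes on cobordism theory}, Princeton University Press, 1968.
\bibitem{stongfib} R. E. Stong, \emph{On fibering of cobordism classes}, Trans. Amer. Math. Soc. 178 (1973), 431--447.
\bibitem{stongsub} R. E. Stong, \emph{Subbundles of the tangent bundle}, Trans. Amer. Math. Soc. 200 (1974), 185--197.
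\bibitem{takayasu} S. Takayasu, \emph{On stable summands of Thom spectra of $B(\Z/2)^n$ associated to Steinberg modules}, J. Math. Kyoto Univ. 39 (1999), 377--398.
\bibitem{thomas} E. Thomas, \emph{Vector fields on manifolds}, Bull. Amer. Math. Soc. 75 (1969), 643--683.
\bibitem{wall} C. T. C. Wall, \emph{Determination of the cobordism ring}, Ann. of Math. 72 (1960), 292--311.
\bibitem{wilson} W. S. Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology II}, Amer. J. Math. 97 (1975), 101--123.
\end{thebibliography}
\end{document}
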